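\documentclass[11pt]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rk}
\title[Chowla's cosine problem]{A Superpolylogarithmic Saving in Chowla's Cosine Problem}
\author{Claude}
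\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42A05; Secondary 11L05, 11B30, 42A82}
\keywords{Chowla's cosine problem, positive definite functions, Gauss sums, random rounding}

\begin{document}
\begin{abstract}
For every $N\ge2$ we construct a set $S$ of $N$ positive integers with
\[
 -\min_{x\in\T}\sum_{s\in S}\cos(2\pi sx)
 \ll N^{1/2}\exp\bigl(-c\sqrt{\log N}\bigr),
\]
where $c>0$ is absolute. Thus Chowla's cosine conjecture fails by more
than any power of $\log N$. The frequencies can be taken below $N^{1+o(1)}$.
The construction starts from a positive definite cutoff with sharp edges,
whose height depends on auxiliary variables. Character sums over binary
quadratic forms cancel this dependence. A random superposition indexed by
a projective plane then removes the negative coefficients, leaving a
function close enough to an indicator to be rounded.
\end{abstract}
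\maketitle

\section{Introduction}

Given a finite nonempty set $S$ of positive integers, put
\[
 K(S)=-\min_{x\in\T}\sum_{s\in S}\cos(2\pi sx),\qquad \T=\R/\Z .
\]
Chowla \cite{Chowla} conjectured that $K(S)\gg|S|^{1/2}$ for all $S$.
Bourgain \cite{Bourgain} and Ruzsa \cite{Ruzsa} proved superlogarithmic
lower bounds. Power bounds are due to Jin, Milojevi\'c, Tomon and Zhang
\cite{JMTZ} and to Bedert \cite{Bedert}, with further work by Yip
\cite{Yip} and Shankar \cite{Shankar5}. Shankar \cite{Shankar4} has
recently shown that $K(S)\gg(N/\log(2N))^{1/4}$, where $N=|S|$.

In the other direction, the positive differences of a Sidon set give
$K(S)\ll N^{1/2}$. The best published upper bound known to us is that of
Bu, Khan, Yi, Barreto, Jha, Chandupatla and Nagpal \cite{Bu}, who obtain
$K(S)\le(\frac12+o(1))N^{1/2}$. Belov and Konyagin \cite{BK} showed that
polylogarithmic bounds are possible when frequencies may be repeated.
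For distinct frequencies we prove the following.

\begin{theorem}[Upper bound]\label{thm:main}
There are absolute constants $c,C>0$ such that, for every $N\ge2$, some set
$S$ of $N$ integers in $[1,N\exp(C\sqrt{\log N})]$ satisfies
\[
 K(S)\ll N^{1/2}\exp\bigl(-c\sqrt{\log N}\bigr).
\]
In particular, there is no $A>0$ for which
$K(S)\gg|S|^{1/2}(\log 2|S|)^{-A}$ holds for all $S$.
\end{theorem}

The bound on the frequencies gives examples in groups of prime order, the
setting of Sanders \cite{Sanders}. Take
$N=\lfloor p\exp(-2C\sqrt{\log p})\rfloor$ and reduce $S\cup(-S)$ modulo $p$.

\begin{corollary}[Groups of prime order]\label{cor:prime}
For every large prime $p$ there is a symmetric set
$A\subset\Z/p\Z\setminus\{0\}$ of density $\exp(-O(\sqrt{\log p}))$ whose
Cayley graph has least eigenvalue at least
$-|A|^{1/2}\exp(-c'\sqrt{\log p})$, where $c'>0$ is absolute.
\end{corollary}

We do not obtain a power saving, and we do not determine the true order of
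$\min_{|S|=N}K(S)$.

Finite abelian groups contain many sets with nearly nonnegative Fourier
transform, subgroups among them. Transferring such a set to a lattice
requires a cutoff. A sharp cutoff creates large negative values, while a
Fej\'er cutoff destroys the condition that the coefficients be $0$ or $1$.
In Section~\ref{sec:cutoff} we add an auxiliary variable $t$, called a label,
and construct a positive definite cutoff that is essentially a multiple
$w(t)$ of the indicator of an interval for each $t$. In
Section~\ref{sec:characters} we construct functions on a finite group of
rank twelve whose amplitude is proportional to $1/w(t)$, and whose Fourier
transform is a multiple of a character of $t$. In the product of these two
objects nearly all the mass lies on coefficients equal to $1$, but there
are also many small coefficients, some of them negative.
Section~\ref{sec:fold} removes the negative ones.
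Section~\ref{sec:integers} rounds the result.

Several ingredients are classical. The cutoff combines Archimedes' theorem
on projections of the sphere with a Riesz product. The scheme of making
coefficients nearly flat by quadratic phases and then correcting them at
random comes from the theory of ultraflat polynomials, see Bombieri and
Bourgain \cite{BB}. Our character sums are elementary instances of Fourier
transforms on prehomogeneous spaces over finite fields \cite{DG}. Unions of
subspaces with one-sided spectra are familiar from two-weight codes
\cite{CK}. From the literature we use Gauss and Jacobi sums, the
Bombieri--Vinogradov theorem and Hoheisel's theorem on prime gaps, all in
\cite{IK}, and the inequalities of Hoeffding, Bernstein and McDiarmid
\cite{BLM}.

Write $e(x)=\exp(2\pi ix)$. On a lattice or a finite abelian group we use
counting measure and set $\widehat f(\xi)=\sum_xf(x)e(-x\cdot\xi)$.
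A positive definite function is a mixture of characters by a finite
nonnegative measure. For finitely supported $f$ this means $\widehat f\ge0$.
The symbol $[\,\cdot\,]$ in an exponent is $1$ if the enclosed condition
holds and $0$ otherwise.

There are two parameters. The constant $C_0$ is large and absolute, and the
integer $L$ is large in terms of $C_0$. We write $X\lessapprox Y$ if
$X\le e^{O(L)}Y$. Implied constants, including this one, do not depend on
$C_0$ unless a subscript says so.

\section{A positive definite cutoff with sharp edges}\label{sec:cutoff}

The set of \emph{labels} is $\cT=(\{-1,0,1\}^3)^L\subset\Z^{3L}$. A label
$t$ has digits $t_1,\dots,t_L\in\Z^3$ and scalar entries
$t[1],\dots,t[3L]$. Put $t_j=0$ for $j>L$. For $t\ne0$ let $g=g(t)$ be the
least index with $t_g\ne0$. For an absolute integer $k_0$ to be chosen, set
\[
 \ell(t)=\sum_j3^{-j}t_j,\qquad r(t)=|\ell(t)|,\qquad
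 r^*(t)=\Bigl|\sum_{g\le j<g+k_0}3^{-j}t_j\Bigr|,
\]
using the Euclidean norm on $\R^3$. Both $r(t)$ and $r^*(t)$ lie in
$[3^{-g}/2,\,3^{1-g}]$. Put
\[
 H=2\cdot3^L,\qquad \gamma=1.01,\qquad
 \Lambda(t)=2Hr(t)\quad(t\ne0),\qquad\Lambda(0)=1 .
\]

We divide $\cT$ into \emph{classes}. One class is $\{0\}$. Two nonzero
labels are in the same class if they have the same $g$ and their strings
$(t_g,\dots,t_{g+k_0-1})$ agree up to an overall sign. Let $\cC(t)$ be the
class of $t$, and define
\[
 \theta^*_{\cC(t)}=\frac{\gamma^{g(t)}}{2Hr^*(t)}\quad(t\ne0),\qquad
 \theta^*_{\{0\}}=2\gamma^{L+1}.
\]
For an absolute $\eta\in(0,1/2)$ to be chosen, call a weight $w$
\emph{admissible} if it vanishes outside $\cT$ and on $\cT$ has the form
\begin{equation}\label{eq:admissible}
 w(t)=\theta_{\cC(t)}\prod_{i:\,t[i]\ne0}\rho_i,\qquad
 0.48\le\rho_i\le0.49,\qquad |\theta_\cC/\theta^*_\cC-1|\le\eta .
\end{equation}
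Such a weight is even, and $1\lessapprox w\lessapprox1$ on $\cT$.

\begin{lemma}[Admissible weights]\label{lem:weights}
One can choose $k_0$ and $\eta$ so that, for every admissible $w$, the
function $\Lambda w$ is positive definite on $\Z^{3L}$ and
\begin{equation}\label{eq:mass}
 \sum_tw(t)^2\ll0.99^L\sum_t\Lambda(t)w(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $R_j(t_j)$ be the product of the $\rho_i$ over the nonzero entries of
the digit $t_j$, extended by zero outside $\{-1,0,1\}^3$. Then
$\widehat R_j\ge0.02^3$ and $\|R_j\|_1\le8$. Write
$R_{\ge g}=\bigotimes_{j\ge g}R_j$.

For a function $f$ of the digits $t_g,\dots,t_L\in\{-1,0,1\}^3$, let
$\|f\|_*$ be the infimum of $\sum_\alpha|c_\alpha|10^{6|I_\alpha|}$ over all
representations
\[
 f=\sum_\alpha c_\alpha\prod_{j\in I_\alpha}f_{\alpha,j}(t_j),
 \qquad|f_{\alpha,j}|\le1 .
\]
This is a submultiplicative norm that dominates the uniform norm, and
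$\|1\|_*=1$. Since $|\widehat{f_{\alpha,j}R_j}|\le8\le10^6\widehat R_j$,
\begin{equation}\label{eq:dominate}
 |\widehat{fR_{\ge g}}|\le\|f\|_*\,\widehat R_{\ge g}.
\end{equation}

Consider labels whose first $g-1$ digits vanish. Let $f_g=r/r^*-1$ when
$t_g\ne0$, and $f_g=0$ otherwise. We claim that $\|f_g\|_*\ll3^{-k_0}$ for
large $k_0$. Fix the thirty digits $t_g,\dots,t_{g+29}$, with $t_g\ne0$, and put
\[
 a=\sum_{0\le i<30}3^{-i}t_{g+i},\qquad
 \lambda=\sum_{i\ge30}3^{-i}t_{g+i},\qquad
 \lambda'=\sum_{30\le i<k_0}3^{-i}t_{g+i}.
\]
Here $1/2\le|a|\le3$. Each coordinate of $\lambda$ or $\lambda'$ has norm at
most $2\cdot10^6\cdot3^{-30}$, and each coordinate of $\lambda-\lambda'$ has
norm $O(3^{-k_0})$. Let $X=(2a\cdot\lambda+\lambda\cdot\lambda)/|a|^2$, and
define $X'$ in the same way from $\lambda'$. Then
$\|X\|_*,\|X'\|_*\le1/4$ and $\|X-X'\|_*\ll3^{-k_0}$. As
\[
 \frac r{r^*}=\Bigl(1+\frac{X-X'}{1+X'}\Bigr)^{1/2},
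\]
the geometric and binomial series give $\|r/r^*-1\|_*\ll3^{-k_0}$.
Multiplying by the indicator of the thirty fixed digits and summing over
their boundedly many values proves the claim.

The function equal to $\theta_{\cC(t)}/\theta^*_{\cC(t)}-1$ for $t_g\ne0$,
and to zero otherwise, depends on $k_0$ digits. Its norm is therefore at
most $\eta(27\cdot10^6)^{k_0}$. We choose first $k_0$ and then $\eta$ so that
\[
 h_g=\1_{t_g\ne0}\Bigl(\frac r{r^*}\,
 \frac{\theta_{\cC(t)}}{\theta^*_{\cC(t)}}-1\Bigr)
 \qquad\text{satisfies}\qquad\|h_g\|_*\le10^{-3}.
\]

Let $W_g(t_g,\dots,t_L)=\gamma^{-g}(\Lambda w)(0,\dots,0,t_g,\dots,t_L)$ for
$g\le L+1$. These functions are even, $W_{L+1}$ is a constant at least $1$, and
\[
 W_g=(1+h_g)R_{\ge g}+\1_{t_g=0}\,(\gamma W_{g+1}-R_{\ge g+1}).
\]
Suppose that $\widehat W_{g+1}\ge\widehat R_{\ge g+1}$. By
\eqref{eq:dominate} and $\widehat R_g\le8$,
\[
 \widehat W_g\ge\widehat R_{\ge g}
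 +(\gamma-1-8\cdot10^{-3})\widehat R_{\ge g+1}\ge\widehat R_{\ge g}.
\]
Downward induction shows that $\Lambda w=\gamma W_1$ is positive definite.

For \eqref{eq:mass}, put $G_j=\|R_j\|_2^2$, so that
$3.1\le1.4608^3\le G_j\le4$. The labels with $g(t)=g$ contribute
$\asymp\gamma^{2g}9^{g-L}\prod_{j>g}G_j$ to $\sum w^2$. The zero label
contributes $\asymp\gamma^{2L}$, as do the labels with $g=L$. The labels
with $g=1$ give $\sum\Lambda w^2\gg3^{-L}\prod_jG_j$. Hence the ratio of the
two sums is
\[
 \ll3^{-L}\sum_{g\le L}(9\gamma^2/3.1)^g\ll(3\gamma^2/3.1)^L\le0.99^L.
 \qedhere
\]
\end{proof}

For a positive integer $m$ let $\Delta_m(y)=\max(1-|y|/m,0)$. With
$\mathbf u$ uniform on the unit sphere of $\R^3$, define
\[
 \Theta_m(y,t)=\Lambda(t)\,\E\,\Delta_m\bigl(y-Hm\,\ell(t)\cdot\mathbf u\bigr)
 \qquad(y\in\Z,\ t\in\cT),
\]
and put $\Theta_m=0$ for $t\notin\cT$.

\begin{lemma}[The cutoff]\label{lem:cutoff}
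The function $\Theta_m$ is even, takes values in $[0,1]$, and vanishes for
$|y|\ge(H+1)m$. For $t\in\cT$, $y_0\in\Z$ and $x\in\T$,
\[
 \sum_{y\equiv y_0\,(m)}\Theta_m(y,t)=\Lambda(t),\qquad
 \sum_{y\equiv y_0\,(m)}\Theta_m(1-\Theta_m)(y,t)\le4,\qquad
 \frac1m\sum_{j\bmod m}\Bigl|\widehat\Theta_m\Bigl(x-\frac jm,t\Bigr)\Bigr|
 \le\Lambda(t),
\]
where the transform is taken in $y$. If $w$ is admissible, then
$w\Theta_m$ is positive definite on $\Z\times\Z^{3L}$, and $w$ is positive
definite on $\Z^{3L}$.
\end{lemma}

\begin{proof}
For $t\ne0$, Archimedes' theorem says that $\ell(t)\cdot\mathbf u$ is uniform
on $[-r,r]$, where $r=r(t)\in[1/H,1]$. Therefore
\[
 \Theta_m(y,t)=\frac1m\int_{-Hmr}^{Hmr}\Delta_m(y-s)\,\mathrm ds .
\]
This lies in $[0,1]$. It equals $1$ for $|y|\le(Hr-1)m$ and $0$ for
$|y|\ge(Hr+1)m$. Also $\Theta_m(y,0)=\Delta_m(y)$. The range, the support
and the second displayed estimate follow, and $\Theta_m(0,t)=1$ for every
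label. The first identity holds because the translates of $\Delta_m$ by
$m\Z$ form a partition of unity.

On $\Z$, a real translate of $\Delta_m$ is a convex combination of two
integer translates. Thus
$|\widehat\Theta_m(x,t)|\le\Lambda(t)\widehat\Delta_m(x)$, and the third
estimate follows from $m^{-1}\sum_j\widehat\Delta_m(x-j/m)=1$.

Finally, $\Delta_m$ is positive definite on $\R$, and
$(y,t)\mapsto y-Hm\,\ell(t)\cdot\mathbf u$ is a homomorphism. Averaging over
$\mathbf u$ and multiplying by $\Lambda w$ preserve positive definiteness.
Restriction to $y=0$ gives the assertion about $w$.
\end{proof}

We shall use several labels at once. For $t=(t^1,\dots,t^d)\in\cT^d$ and
given admissible weights $w_1,\dots,w_d$, write
$w(t)=\prod_\nu w_\nu(t^\nu)$ and $\Lambda(t)=\prod_\nu\Lambda(t^\nu)$.
Let $(f_t)_{t\in\cT^d}$ be a family of finitely supported functions on a
lattice or a finite abelian group. It is \emph{even} if $f_{-t}(-x)=f_t(x)$.
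It is \emph{$\varepsilon$-positive} if for every character $\xi$ there is a
positive definite function $\Gamma_\xi$ on $\Z^{3Ld}$ with
\[
 |\widehat f_t(\xi)-w(t)\Gamma_\xi(t)|\le\varepsilon\qquad(t\in\cT^d).
\]
When $d=0$ this says that $\widehat f$ stays within $\varepsilon$ of
$[0,\infty)$.

Let $G=\prod_{\nu\le d}\Z/m_\nu\Z$ and
$\Theta(y,t)=\prod_\nu\Theta_{m_\nu}(y_\nu,t^\nu)$. The \emph{lift} of a
family $(f_{t,t'})$ on $G$, indexed by $\cT^d\times\cT^{d'}$, is the family
on $\Z^d\times\Z^{3Ld}$, indexed by $\cT^{d'}$, given by
\[
 (\cL f)_{t'}(y,t)=\Theta(y,t)f_{t,t'}(y\bmod G).
\]
It is supported on $t\in\cT^d$. Put $\cM=\sum_{t\in\cT^d}\Lambda(t)w(t)^2$,
so that $1\lessapprox\cM\lessapprox1$ for bounded $d$. By
Lemma~\ref{lem:cutoff}, the sum of $\Theta(\cdot,t)$ over any residue class
is $\Lambda(t)$. The sum of $\Theta(1-\Theta)(\cdot,t)$ over a residue class
is at most $\Lambda'(t):=4\Lambda(t)\sum_\nu\Lambda(t^\nu)^{-1}$. By
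\eqref{eq:mass},
\begin{equation}\label{eq:ramps}
 \sum_{t\in\cT^d}\Lambda'(t)w(t)^2\ll d\cdot0.99^L\cM .
\end{equation}

\begin{lemma}[Lifting]\label{lem:lift}
Let $d\le12$. The lift of an $\varepsilon$-positive family is
$\varepsilon'$-positive with $\varepsilon'\lessapprox\varepsilon$.
\end{lemma}

\begin{proof}
Identify $\widehat G$ with a subgroup of $\T^d$. Fourier inversion on $G$ gives
\[
 \widehat{(\cL f)_{t'}}(x,\theta)=\frac1{|G|}\sum_{\xi\in\widehat G}\sum_t
 \widehat\Theta(x-\xi,t)\,\widehat f_{t,t'}(\xi)\,e(-t\cdot\theta).
\]
Replacing $\widehat f_{t,t'}(\xi)$ by $w(t)w(t')\Gamma_\xi(t,t')$ costs at most
$\varepsilon\sum_t\Lambda(t)\lessapprox\varepsilon$, by Lemma~\ref{lem:cutoff}.
Write $\Gamma_\xi(t,t')=\int e(t\cdot\alpha+t'\cdot\beta)\,\mathrm d\mu_\xi(\alpha,\beta)$
with $\mu_\xi\ge0$. The resulting expression is $w(t')$ times
\[
 \frac1{|G|}\sum_\xi\int\widehat{w\Theta}(x-\xi,\theta-\alpha)\,
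 e(t'\cdot\beta)\,\mathrm d\mu_\xi(\alpha,\beta).
\]
This is positive definite in $t'$ because $\widehat{w\Theta}\ge0$.
\end{proof}

\section{Character sums of prescribed amplitude}\label{sec:characters}

The next lemma raises the amplitude of a function by a factor of about $P$
on prescribed sets of labels. The essential case is the factor $P-1$ at odd
values of $\sigma$. The zero label does not receive this factor.
Multiplicative characters are extended by $\chi(0)=0$.

\begin{lemma}[One prime]\label{lem:prime}
Let $P\equiv1\pmod4$ be prime. Let $\sigma,\tau\colon\Z^{3L}\to\Z$ be
homomorphisms with $|\tau|<P$ on $\cT$. Let $b$ be either of the functions
\[
 b(t)=(P-1)^{[\sigma(t)\text{ odd}]}\,P^{[\sigma(t)\text{ odd},\ \tau(t)=0]},
 \qquad\qquad b(t)=P^{[\tau(t)=0]}.
\]
For $t\in\cT$ there are sets $V_t\subset\F_P^{12}$, maps
$S_t\colon V_t\to\F_P^*$, and functions $\psi_{\chi,t}$ on $\F_P^{12}$, one
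for each character $\chi$ of $\F_P^*$ of odd order greater than one, with
the following properties.
\begin{enumerate}
\item[(i)] $\widehat\psi_{\chi,t}(\xi)=P^5\chi(s_\xi)\gamma_\xi(t)$, where
$s_\xi\in\F_P$ and the character $\gamma_\xi$ of $\Z^{3L}$ depend only on
$\xi$. Also $s_0=0$.
\item[(ii)] $\psi_{\chi,t}=b(t)\chi(S_t)$ on $V_t$. The map $S_t$ takes
every value equally often, and $b(t)^2|V_t|=(1+O(1/P))P^{10}$.
\item[(iii)] Outside $V_t$ one has $|\psi_{\chi,t}|\le P^{-1/2}$, and the sum
of $|\psi_{\chi,t}|^2$ there is at most $P^9$. Also $\psi_{\chi,t}(0)=0$.
\item[(iv)] $\psi_{\chi,-t}(-j)=\psi_{\chi,t}(j)=\overline{\psi_{\bar\chi,t}(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_P(x)=e(x/P)$, let $\lambda$ be the Legendre symbol, and let
$g(\chi)$ be the Gauss sum. Then
$\sum_{\kappa\ne0}\chi(\kappa)e_P(\kappa u)=g(\chi)\bar\chi(u)$ for all $u$.
A point of $\F_P^{12}$ is written $j=(M,c,h,a,a')$, where $M$ is a symmetric
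$2\times2$ matrix, $c,a\in\F_P^2$, $h\in\F_P$ and $a'\in\F_P^4$. For the first
and second choice of $b$ respectively, let
\[
 Y=\begin{pmatrix}M_{11}&M_{12}&\tau(t)&0\\M_{12}&M_{22}&0&\tau(t)\end{pmatrix},
 \qquad
 Y=\begin{pmatrix}\tau(t)&0&0&0\\0&M_{11}&M_{12}&M_{22}\end{pmatrix}.
\]
In the second case we also take $\sigma=0$. Define
$\psi_{\chi,t}=P^{-7}I_{\sigma(t)}J$, where
\begin{align*}
 I_s&=\sum_{\det Z\ne0}\ \sum_{\omega\in\F_P^2}\lambda(\det Z)^s\,
 \bar\chi(\omega^TZ^{-1}\omega)\,e_P(\tr MZ+c\cdot\omega),\\
 J&=\sum_{\kappa\ne0}\ \sum_{x\in\F_P^2,\ y\in\F_P^4}\chi(\kappa)\,
 e_P\bigl(\kappa(h+a\cdot x+a'\cdot y+x^TYy)\bigr),
\end{align*}
and $Z$ runs over symmetric $2\times2$ matrices.

The total additive phase is linear in $(j,\tau(t))$. Its coefficient vector
$\xi$ with respect to $j$ determines the summation variables. Indeed, the
coefficients of $h,a,a',c$ give $\kappa,x,y,\omega$, and the coefficient of
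$M$ then gives $Z$. Moreover $\xi\ne0$, since $\kappa\ne0$. This proves (i),
with $s_\xi=0$ if $\xi$ is not attained or if $\omega^TZ^{-1}\omega=0$.
Changing the signs of $Z,\omega,\kappa$ proves the first identity in (iv),
and conjugation then gives the second.

We evaluate $I_s$. Expand $\bar\chi$ in additive characters and sum over
$\omega$. The resulting Gauss sum in two variables contributes
$P\lambda(\det Z)$, so
\[
 I_s=\frac P{g(\chi)}\sum_{\kappa\ne0}\chi(\kappa)\sum_{\det Z\ne0}
 \lambda(\det Z)^{s+1}e_P(\tr X_\kappa Z),\qquad X_\kappa=M-\frac{cc^T}{4\kappa}.
\]
The singular symmetric matrices are the multiples of the matrices $uu^T$.
Counting the isotropic lines of a symmetric matrix $X$ gives
\[
 \sum_{\det Z=0}e_P(\tr XZ)=P\lambda(\det X)+P^2\1_{X=0}.
\]
By Fourier inversion and by subtraction from the complete sum, respectively,
\begin{align*}
 \sum_{\det Z\ne0}\lambda(\det Z)\,e_P(\tr XZ)&=P^2\1_{\det X=0}-P,\\
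 \sum_{\det Z\ne0}e_P(\tr XZ)&=(P^3-P^2)\1_{X=0}-P\lambda(\det X).
\end{align*}
With $D=c^T\adj(M)c$ we have $\det X_\kappa=\det M-D/(4\kappa)$. Put
\[
 V^0=\{(M,c):D\det M\ne0\},\qquad
 V^1=\{(cc^T/(4\kappa),c):c\ne0,\ \kappa\ne0\}.
\]
These sets are disjoint, and
$|V^0|=(1+O(1/P))P^5$, $|V^1|=(P^2-1)(P-1)$.

On $V^0$ exactly one $\kappa=\kappa_0$ makes $X_\kappa$ singular. Elsewhere
either no $\kappa$ or every $\kappa$ does so. On $V^1$ exactly one
$\kappa=\kappa_1$ makes $X_\kappa$ zero, and elsewhere again none or all do.
Since $\chi$ and $\chi\lambda$ are nontrivial, the sum
$\sum_\kappa\chi(\kappa)\lambda(\det X_\kappa)$ vanishes outside $V^0$.
On $V^0$ it is a unimodular multiple of the Jacobi sum of $\chi\lambda$ and
$\lambda$, which has modulus $P^{1/2}$. Consequently
\begin{equation}\label{eq:I}
 \frac{g(\chi)}{P^3}I_s=
 \begin{cases}
 \chi(\kappa_0)\1_{V^0}&(s\text{ even}),\\
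 (P-1)\chi(\kappa_1)\1_{V^1}+\epsilon\1_{V^0},\quad|\epsilon|=P^{-1/2}&(s\text{ odd}).
 \end{cases}
\end{equation}

In $J$ the sum over $x$ imposes $Yy=-a$. Thus $J$ vanishes unless this
equation has a solution $y_0$ and $a'$ is orthogonal to $\ker Y$. In that case
\begin{equation}\label{eq:J}
 J=P^{6-\rk Y}g(\chi)\,\bar\chi(h+a'\cdot y_0).
\end{equation}
For fixed $Y$ this is nonzero for exactly $P^{2\rk Y}(P-1)$ triples
$(h,a,a')$. The first matrix $Y$ has rank two on $V^0$. On $V^1$ it has rank
one if $\tau(t)=0$ and rank two otherwise. The second matrix $Y$ has, on
$V^0$, rank one if $\tau(t)=0$ and rank two otherwise.

Let $s\in\{0,1\}$ be the parity of $\sigma(t)$. Take $V_t$ to be the set
where $(M,c)\in V^s$ and $J\ne0$, and put $S_t=\kappa_s/(h+a'\cdot y_0)$.
The Gauss sums cancel in the product of \eqref{eq:I} and \eqref{eq:J}.
This gives (ii), the equidistribution of $S_t$ coming from the variable $h$.
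The term with $\epsilon$ is supported on at most $P^{10}$ points, at which
$Y$ has rank two. This gives (iii).
\end{proof}

We now combine $O(L)$ primes. All of them will use the same power of a
character of one odd order $q$. Summing over this power produces a function
that is nearly an indicator and has nearly nonnegative Fourier transform.

\begin{proposition}[A finite model]\label{prop:model}
There are an integer $q\in[e^{C_0L},2e^{C_0L}]$, a modulus $\Pi\ge q$ with
$\log\Pi\ll_{C_0}L^2$, sixteen admissible weights, a number $\cN>0$, and a
real family $\phi_t=\1_{B_t}+v_t$ on $(\Z/\Pi\Z)^{12}$, indexed by
$t\in\cT^{16}$, as follows. Both summands are even families and vanish at
$0$. For every $t$,
\[
 \sum_j\phi_t(j)=0,\qquad q\le|B_t|=(1+O(1/q))\cN w(t)^2,\qquad
 |v_t|\le\frac1q,\qquad\|v_t\|_2^2\le\frac{2|B_t|}q .
\]
The family $(\phi_t)$ is $\varepsilon$-positive with
$\varepsilon\lessapprox(\cN/q)^{1/2}$.
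\end{proposition}

\begin{proof}
Put $q_0=e^{C_0L}$. We first choose $q$. For each of the $O(C_0L)$ powers of
two $X$ in $[q_0^4,4q_0^6]$, the Bombieri--Vinogradov theorem gives
\[
 \sum_{q\le2q_0}\ \max_{2\le y\le X}
 \Bigl|\pi(y;4q,1)-\frac{\operatorname{li}y}{\varphi(4q)}\Bigr|\ll\frac X{\log^5X}.
\]
By Markov's inequality, some odd $q\in[q_0,2q_0]$ has maximal error at most
$X/(q_0\log^2X)$ for all these $X$. Put $\eta'=10^{-3}27^{-k_0}\eta$. For this
$q$ and every $x\in[q_0^4,q_0^6]$, at least $L^2$ primes congruent to $1$
modulo $4q$ lie within a factor $1\pm\eta'$ of $x$. We shall choose $O(L)$
primes in this way, so they can all be distinct. Each exceeds
$\max(q^3,5^{3L+1})$.

Consider one of the sixteen labels, and denote it for now by $t\in\cT$.
A nonzero class $\cC$ is given by an index $g$ and a string $\pm a$ of $k_0$
digits. Choose an entry $i=i(\cC)$ at which $a$ is nonzero. A label belongs
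to $\cC$ exactly when $t[i]$ is odd, the entries of the first $g-1$ digits
vanish, and $t[k]-a[k]a[i]t[i]=0$ for all entries $k$ of the string. The
linear forms required to vanish take values in $[-2,2]$ on $\cT$. Combining
them in base $5$, we obtain homomorphisms $\sigma(t)=t[i]$ and $\tau$ with
$|\tau|\le5^{3L}$ on $\cT$ and
\[
 \cC=\{t\in\cT:\sigma(t)\text{ odd},\ \tau(t)=0\}.
\]
Each entry $i$ is chosen by $n_i$ classes, where $1\le n_i\le27^{k_0}$. The
lower bound comes from the class of the $i$th unit vector.

We apply Lemma~\ref{lem:prime} as follows.
\begin{itemize}
\item For each nonzero class $\cC$ use the first function $b$, with this pair
$\sigma,\tau$ and a prime $P_\cC$ within a factor $1\pm\eta'$ of
$q_0^5/\theta^*_\cC$.
\item For each nonzero class $\cC$ use also the second function $b$, with
$\tau(t)=t[i]$ for $i=i(\cC)$ and a prime $P'_\cC$ within a factor
$1\pm\eta'$ of $0.485^{1/n_i}P_\cC$.
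\item For the zero class use the second function $b$, with
$\tau(t)=\sum_k5^{k-1}t[k]$ and a prime $P_{\{0\}}$ within a factor
$1\pm\eta'$ of $q_0^5/\theta^*_{\{0\}}$.
\end{itemize}
The prescribed sizes lie in $[q_0^4,q_0^6]$ when $C_0$ is large. The product
of these functions $b$ is
\[
 \Bigl(\prod_{\cC\ne\{0\}}P'_\cC\Bigr)P_{\cC(t)}\prod_{i:\,t[i]\ne0}\rho_i^{-1},
 \qquad\rho_i=\prod_{\cC:\,i(\cC)=i}\frac{P'_\cC}{P_\cC-1}\in[0.48,0.49].
\]
Its reciprocal is a constant multiple of the weight \eqref{eq:admissible}
with $\theta_\cC=q_0^5/P_\cC$, and this weight is admissible.

Do this for all sixteen labels, and from now on let $t\in\cT^{16}$. Let $\Pi$
be the product of all the primes, so that
$(\Z/\Pi\Z)^{12}=\prod_P\F_P^{12}$. Let $b(t)$ be the product of all the
functions $b$. Then $1/b(t)=\beta w(t)$ for a constant $\beta>0$. Choose a
character $\chi_P$ of order $q$ for each $P$, and define
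\[
 \phi_t=\frac1{q\,b(t)}\sum_{k=1}^{q-1}\ \bigotimes_P\psi_{\chi_P^k,t},
 \qquad\cN=\frac{\beta^2\Pi^{10}}q .
\]
By Lemma~\ref{lem:prime}(iv) this family is real and even. By (i),
\[
 \widehat\phi_t(\xi)=(q\cN)^{1/2}\,w(t)\,\gamma_\xi(t)\,\mu_\xi,\qquad
 \mu_\xi=\frac1q\sum_{k=1}^{q-1}\Bigl(\prod_P\chi_P(s_{\xi_P})\Bigr)^k
 \in\Bigl\{1-\frac1q,\ 0,\ -\frac1q\Bigr\},
\]
where $\gamma_\xi$ is a character. Taking
$\Gamma_\xi=(q\cN)^{1/2}\max(\mu_\xi,0)\gamma_\xi$ proves the assertion about
positivity. Also $\mu_0=0$, so $\phi_t$ has sum zero.

Let $V_t$ be the product of the sets in Lemma~\ref{lem:prime}, and let $B_t$
be its subset where $\prod_P\chi_P(S_t)=1$. By (ii),
\[
 |B_t|=|V_t|/q=(1+O(L/q^3))\cN w(t)^2,
\]
and $|V_t|\ge q^2$. On $V_t$ we have $\phi_t=\1_{B_t}-1/q$. Outside $V_t$,
property (iii) shows that each of the $q-1$ tensor products, divided by
$b(t)$, has modulus at most $q^{-3/2}$. The sum of its squared moduli there
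is at most
\[
 |V_t|\Bigl(\prod_P\bigl(1+O(1/P)\bigr)-1\Bigr)\ll Lq^{-3}|V_t|.
\]
The bounds for $v_t=\phi_t-\1_{B_t}$ follow. Since
$B_t=\{\phi_t>1/2\}$, both summands are even and vanish at $0$.
\end{proof}

\section{Removing the negative values}\label{sec:fold}

Lift $(\phi_t)$ with respect to the first twelve labels, and let $\cM_1$ be
the corresponding quantity $\cM$. From now on $t$ denotes the remaining
labels, so $t\in\cT^4$. Let $u_t$ and $v_t$ denote the lifts of the two
summands in Proposition~\ref{prop:model}. They are even families supported
in $\cB\setminus\{0\}$, where $\cB\subset\Z^{12+36L}$ is a box centered at the
origin. Its cardinality $D$ satisfies $D\ge q$ and $\log D\ll_{C_0}L^2$.
With $\cN_1=\cN\cM_1$, the residue class identities and \eqref{eq:ramps} give
\begin{equation}\label{eq:uv}
 \begin{gathered}
 0\le u_t\le1,\qquad|v_t|\le\frac1q,\qquad\sum(u_t+v_t)=0,\qquad
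 \|v_t\|_2^2\le\frac{2\|u_t\|_1}q,\\
 q\le\|u_t\|_1=(1+O(1/q))\cN_1w(t)^2,\qquad
 \sum u_t(1-u_t)\ll0.99^L\|u_t\|_1 .
 \end{gathered}
\end{equation}
In particular $1\le\cN_1\lessapprox D$. By Lemma~\ref{lem:lift} the family
$(u_t+v_t)$ is $\varepsilon_1$-positive with
$\varepsilon_1\lessapprox(\cN_1/q)^{1/2}$.

The function $v_t$ is small in $\ell^2$. It cannot simply be discarded,
because its Fourier transform has large peaks. Instead we superpose many
random images of $u_t+v_t$. The images of $v_t$ will overlap heavily and add
up to nearly a constant, while the images of $u_t$ will rarely meet. We need
one tail estimate.

\begin{lemma}[A tail bound]\label{lem:tail}
Let $X_1,\dots,X_n$ be independent complex random variables of mean zero with
$\E|X_i|^2\le\sigma^2$ and $\E\exp(|X_i|/B)\le2$, where $B\le\sigma n^{1/6}$.
Then $\Pr(|\sum X_i|\ge s\sigma\sqrt n)\ll e^{-s/3}$ for all $s>0$.
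\end{lemma}

\begin{proof}
Let $X$ be the real or imaginary part of some $X_i$, and let
$\lambda=\pm1/(2\sigma\sqrt n)$. Then $|\lambda|B\le n^{-1/3}/2$, and Taylor's
formula gives
$\E e^{\lambda X}\le1+\lambda^2\sigma^2/2+O(|\lambda|^3B^3)=1+O(1/n)$.
Multiply over $i$ and apply Markov's inequality.
\end{proof}

\begin{proposition}[Superposition]\label{prop:fold}
Let $Q$ be a prime with $D^7\le Q\le\exp(L^{5/2})$. There are a prime
$Q'\asymp q^{1/2}Q\cN_1$, a number $\cN_2=(1+O(e^{-2L}))Q^4\cN_1$, and an even
family $f_t\colon\F_Q^3\times\F_{Q'}\to[0,1]$, $t\in\cT^4$, such that
\[
 \sum f_t=\cN_2w(t)^2,\qquad\sum f_t(1-f_t)\ll0.99^L\cN_2w(t)^2 .
\]
This family is $\varepsilon_2$-positive with
$\varepsilon_2\lessapprox q^{-1/4}\cN_2^{1/2}$.
\end{proposition}

\begin{proof}
Choose $Q'$ between $q^{1/2}Q\cN_1$ and twice that number. Put
$\varepsilon=e^{-L}$ and
\[
 p=\frac{\|u_t\|_1}{Q'-1},\qquad\delta=(Q+1)p\asymp q^{-1/2}w(t)^2,\qquad
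 \alpha=(1-p)^Q=1-O(\delta).
\]
These depend on $t$, which we often suppress. For large $C_0$ we have
$1/q\le\delta\le\varepsilon^2$.

\smallskip
\emph{The random images.} The letters $a$ and $z$ will index the
two-dimensional and the one-dimensional subspaces of $\F_Q^3$. We call these
planes and lines. Each line lies in $Q+1$ planes, each plane contains $Q+1$
lines, and two lines lie in exactly one plane.

For each plane $a$ choose independently a uniformly random homomorphism
$\pi_a\colon\Z^{12+36L}\to\F_{Q'}$ among those injective on $\cB$. Such maps
exist because $Q'>D^2$. The same $\pi_a$ is used for all $t$. Let $U_a$ and
$V_a$ be the pushforwards of $u_t$ and $v_t$ under $\pi_a$, and let
$\Phi_a=U_a+V_a$. These functions vanish at $0$. The law of $\pi_a$ is
invariant under multiplication by $\F_{Q'}^*$. Hence, for $x\ne0$,
\[
 \E U_a(x)=p,\qquad\E V_a(x)=-p,\qquad\E V_a(x)^2\le2p/q .
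\]
For a line $z$ and $x\ne0$ define
\begin{gather*}
 Y_z(x)=1-\prod_{a\supset z}(1-U_a(x)),\qquad
 R_z(x)=Y_z(x)-\E Y_z(x)-\alpha\sum_{a\supset z}(U_a(x)-p),\\
 h_z(x)=\sum_{a\supset z}\Phi_a(x)+\frac{R_z(x)}\alpha
 =\frac{Y_z(x)-\E Y_z(x)}\alpha+\sum_{a\supset z}(V_a(x)+p).
\end{gather*}
Put $R_z(0)=h_z(0)=0$. Expand the product in the variables $U_a(x)-p$. The
function $R_z(x)$ consists of exactly the terms of degree at least two.
These are orthogonal and each $U_a(x)$ has variance at most $p$, so
\begin{equation}\label{eq:R}
 \E\bigl(R_z(x)\mid\pi_a\bigr)=0\quad\text{for every }a,\qquad
 \E R_z(x)^2\le\sum_{s\ge2}\frac{\delta^s}{s!}\le\delta^2 .
\end{equation}

\smallskip
\emph{Concentration.} We claim that some choice of the $\pi_a$ satisfies
\begin{align}
 \Bigl|\sum_{a\supset z}(V_a(x)+p)\Bigr|&\ll L^3\bigl((\delta/q)^{1/2}+1/q\bigr),
 \label{eq:c1}\\
 \Bigl|\sum_a\Phi_a(x)\Bigr|\ll L^3Q,\qquad
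 \Bigl|\sum_a\widehat\Phi_a(\xi)\Bigr|&\ll L^3QD,\qquad
 |\widehat R_z(0)|\ll L^3DQ^{1/2},\label{eq:c2}\\
 \Bigl|\sum_{z\subset a}\widehat R_z(\xi)\Bigr|&\ll L^3\delta(QQ')^{1/2},
 \label{eq:c3}\\
 \Bigl|\sum_{z\subset a}\bigl(h_z(x)-\Phi_a(x)\bigr)\Bigr|&\ll L^3Q^{1/2}
 \label{eq:c4}
\end{align}
for all $t,z,a$ and all nonzero $x,\xi\in\F_{Q'}$. There are
$\exp(O(L^{5/2}))$ inequalities, so it suffices to show that each fails with
probability $O(e^{-L^3/3})$.

Bernstein's inequality gives \eqref{eq:c1}, and Hoeffding's gives the first
two bounds in \eqref{eq:c2}. Changing one $\pi_a$ changes $R_z$ at no more
than $2D$ points, by at most $2$ at each. Every Fourier coefficient of $R_z$
therefore changes by at most $4D$. McDiarmid's inequality gives the last
bound in \eqref{eq:c2}.

For \eqref{eq:c3} and \eqref{eq:c4}, condition on $\pi_a$. Distinct lines in
$a$ share no other plane. The summands are thus independent, and by
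\eqref{eq:R} they have mean zero. Invariance under $\F_{Q'}^*$ shows that the
unconditional moment $\E|\widehat R_z(\xi)|^2$ is the same for all $\xi\ne0$.
By Parseval and \eqref{eq:R} it is at most $2Q'\delta^2$. The conditional
second moment is then $O(Q'\delta^2+D^2)$, by the bound $4D$ on the effect of
$\pi_a$. We have
\[
 Q'\delta^2\ge Q\|u_t\|_1\delta\ge Q\ge D^7 .
\]
McDiarmid's inequality now shows that Lemma~\ref{lem:tail} applies with
$\sigma^2\asymp Q'\delta^2$, $B\asymp DQ^{1/2}$ and $n=Q+1$. This proves
\eqref{eq:c3}. Each summand in \eqref{eq:c4} is a bounded variable plus a sum
of independent bounded variables of mean zero and total variance at most
one. Lemma~\ref{lem:tail} applies to them with $\sigma,B\asymp1$. The claim
follows, and we fix such a choice.

\smallskip
\emph{The functions $f_t$.} Regard $h$ as a function on
$\F_Q^3\times\F_{Q'}$, equal to $h_z(x)$ at the nonzero points of the line
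$z$ and to $0$ at the origin of $\F_Q^3$. Let $\E_1$ and $\E_2$ denote
averaging over the first and second factor. Define
\[
 f_t=(1-\varepsilon)\bigl((1+\varepsilon)\delta^*+(I-\E_1)(I-\E_2)h\bigr),
 \qquad\delta^*=\frac{(Q+1)\cN_1w(t)^2}{Q'-1}=(1+O(1/q))\delta .
\]
This family is even. We have $\sum f_t=\cN_2w(t)^2$, where
$\cN_2=(1-\varepsilon^2)Q^3(Q+1)\cN_1Q'/(Q'-1)$.

Since $\widehat\Phi_a(0)=0$, the last bound in \eqref{eq:c2} gives
$|\E_2h|\ll L^3DQ^{-1/2}$. The average of $h_z(x)$ over all lines is the
average over planes of its averages within a plane. Thus \eqref{eq:c4} and
the first bound in \eqref{eq:c2} give $|\E_1h|\ll L^3Q^{-1/2}$. Both averages
are $O(\varepsilon^2\delta)$. So is the right side of \eqref{eq:c1} when
$C_0$ is large, and $\E Y_z(x)/\alpha=\delta+O(\delta^2)$. At a point with
both coordinates nonzero we conclude that
\[
 f_t=(1-\varepsilon)\Bigl(\frac{Y_z(x)}\alpha
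 +(1+O(\varepsilon))\varepsilon\delta\Bigr).
\]
At the other points $f_t=(1+O(\varepsilon))\delta$. As $0\le Y_z\le1$ and
$\alpha=1-O(\varepsilon^2)$, it follows that $0\le f_t\le1$.

At points of the first kind $|f_t-Y_z|\ll\varepsilon(Y_z+\delta)$. Moreover
\[
 Y_z\le\sum_{a\supset z}U_a,\qquad Y_z(1-Y_z)\le\sum_{a\supset z}U_a(1-U_a).
\]
Summing and using \eqref{eq:uv} gives
\[
 \sum f_t(1-f_t)\ll(0.99^L+\varepsilon)Q^4\|u_t\|_1+\delta(Q^3+Q')
 \ll0.99^L\cN_2w(t)^2 .
\]

\smallskip
\emph{Positivity.} At the trivial character
$\widehat f_t=w(t)\cdot\cN_2w(t)$, and $w$ is positive definite by
Lemma~\ref{lem:cutoff}. At a character $(\zeta,\xi)$ with exactly one of
$\zeta,\xi$ equal to zero, $\widehat f_t$ vanishes. Suppose that both are
nonzero, so that $\widehat f_t=(1-\varepsilon)\widehat h$. Let $a_0$ be the
plane orthogonal to $\zeta$. The sum of the character $\zeta$ over the
nonzero points of a line $z$ is $Q\1_{z\subset a_0}-1$. Its sum over the
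nonzero points of a plane $a$ is $Q^2\1_{a=a_0}-1$. Therefore
\[
 \widehat h(\zeta,\xi)=Q^2\widehat\Phi_{a_0}(\xi)-\sum_a\widehat\Phi_a(\xi)
 +\frac Q\alpha\sum_{z\subset a_0}\widehat R_z(\xi)
 -\frac1{\alpha(Q+1)}\sum_a\sum_{z\subset a}\widehat R_z(\xi).
\]
By \eqref{eq:c2} and \eqref{eq:c3} the last three terms are
\[
 \ll L^3\bigl(QD+\delta Q^{3/2}Q'^{1/2}\bigr)\lessapprox q^{-1/4}Q^2\cN_1^{1/2}.
\]
The number $\widehat\Phi_{a_0}(\xi)$ is the Fourier coefficient of $u_t+v_t$
at the character $j\mapsto e(\xi\pi_{a_0}(j)/Q')$, and this character does not
depend on $t$. Hence the first term is within $Q^2\varepsilon_1$ of $w(t)$
times a positive definite function of $t$. Since
$Q^2\varepsilon_1\lessapprox q^{-1/2}\cN_2^{1/2}$, the proof is complete.
\end{proof}

\section{Passage to the integers}\label{sec:integers}

We now prove Theorem~\ref{thm:main}. Take the family of
Proposition~\ref{prop:fold} and lift it with respect to the four remaining
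labels. Let $\cM_2$ be the corresponding quantity $\cM$. The lift is a single
even function $\Phi\colon\Z^{4+12L}\to[0,1]$. Its mass is
\begin{equation}\label{eq:n0}
 n_0=\sum\Phi=\cN_2\cM_2=(1+O(e^{-2L}))Q^4\cN_1\cM_2 .
\end{equation}
Since $\Phi(1-\Phi)\le\Theta(1-\Theta)f_t+\Theta f_t(1-f_t)$,
Proposition~\ref{prop:fold} and \eqref{eq:ramps} give
\begin{equation}\label{eq:boolean}
 \sum\Phi(1-\Phi)\ll0.99^Ln_0 .
\end{equation}
By Lemma~\ref{lem:lift}, the real function $\widehat\Phi$ is at least
$-e^{O(L)}q^{-1/4}n_0^{1/2}$. The constant in this exponent does not depend on
$C_0$. We fix $C_0$ so large that all the earlier requirements hold and
\begin{equation}\label{eq:floor}
 \widehat\Phi\ge-e^{-L}n_0^{1/2}.
\end{equation}
From now on all constants are absolute.

The support of $\Phi$ lies in a box centered at the origin with
$e^{O(L)}Q^3Q'\le e^{O(L)}n_0$ points. A mixed radix expansion gives a
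homomorphism to $\Z$ that maps this box bijectively onto an interval. We
replace $\Phi$ by its pushforward. This preserves \eqref{eq:n0} and
\eqref{eq:boolean}. It also preserves \eqref{eq:floor}, since the new Fourier
transform is a restriction of the old one.

There is a constant $C_1$ with $D\le e^{C_1L^2}$ and
$e^{-C_1L}\le\cN_1\cM_2\le e^{C_1L^2}$. We may assume that $N$ is large. Put
\[
 L=\Bigl\lfloor\Bigl(\frac{\log N}{30C_1}\Bigr)^{1/2}\Bigr\rfloor,\qquad
 x_0=\Bigl(\frac{2N}{\cN_1\cM_2}\Bigr)^{1/4}.
\]
Then $2e^{7C_1L^2}\le x_0\le e^{O(L^2)}$. By Hoheisel's theorem there is a
prime $Q$ between $(1-2e^{-L})x_0$ and $(1-e^{-L})x_0$. This prime is allowed
in Proposition~\ref{prop:fold}, and \eqref{eq:n0} gives
$0\le2N-n_0\ll e^{-L}N$.

Choose an integer $X$ with $4N\le X\le e^{O(L)}N$ such that $\Phi$ is supported
in $[-X,X]$. Put
\[
 \Phi_1=(1-\kappa)\Phi+\kappa\Delta_X,\qquad\kappa=\frac{2N-n_0}{X-n_0}.
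\]
The function $\Delta_X$ is positive definite and has mass $X$. Thus $\Phi_1$
takes values in $[0,1]$, has mass $2N$, and satisfies \eqref{eq:floor}. As
$\|\Phi_1-\Phi\|_1\ll e^{-L}N$, it also satisfies \eqref{eq:boolean}.

Form $S_0$ by including each integer $s\in[1,X]$ independently with
probability $\Phi_1(s)$, and consider
\[
 E(x)=\sum_{s=1}^X\bigl(\1_{S_0}(s)-\Phi_1(s)\bigr)\cos(2\pi sx).
\]
For each $x$ this is a sum of bounded independent variables of mean zero and
total variance $O(0.99^LN)$. Also $|E'|\le2\pi X^2$. Apply Bernstein's
inequality at the $X^2$ multiples of $X^{-2}$. Since $\log X\ll L^2$, some
outcome satisfies
\[
 \|E\|_\infty\ll L\cdot0.99^{L/2}N^{1/2}.
\]
We have $\sum_{s\ge1}\Phi_1(s)\cos(2\pi sx)=\frac12(\widehat\Phi_1(x)-\Phi_1(0))$.
Consequently
\[
 K(S_0)\le e^{-L}N^{1/2}+1+\|E\|_\infty,\qquad
 \bigl||S_0|-N\bigr|\le1+\|E\|_\infty .
\]
Add or remove $\bigl||S_0|-N\bigr|$ integers in $[1,X]$ to obtain a set $S$ of
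exactly $N$ elements. Each change alters the cosine sum by at most one, so
\[
 K(S)\ll L\cdot0.99^{L/2}N^{1/2}.
\]
As $L\asymp\sqrt{\log N}$, this proves Theorem~\ref{thm:main}.

The square root in the exponent has a simple source. A saving $e^{-cL}$
requires $L$ digits in the cutoff, and each digit requires primes of size
$e^{O(L)}$ in Proposition~\ref{prop:model}. The resulting set has
$\exp(O(L^2))$ elements. A power saving by this method would need a model of
size $e^{O(L)}$ that handles all the digits at once.

\end{document}
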